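\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tour}{tour}
\DeclareMathOperator{\opt}{opt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Universal tours beat the logarithm by a power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A linear order on the unit square prescribes a tour through each of its finite subsets. The order given by a space-filling curve loses a factor $O(\log n)$ against the shortest tour on sets of $n$ points, and Bertsimas and Grigni conjectured that no order does better. We prove that for every $n$ there is an order which loses only $(\log n)^{2/3+o(1)}$. The previous best bound was $O(\log n/\log\log n)$. An exponent smaller than one is also obtained in every finite-dimensional normed space.
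\end{abstract}

\maketitle

\section{Introduction}

Let $\prec$ be a linear order on a subset $E$ of a normed space. Visiting the points of a finite set $S\subset E$ in this order, and then returning to the first one, gives a closed polygonal line of length $\tour_\prec(S)$. The \emph{universal travelling salesman problem} asks for an order which makes this length close to the length $\opt(S)$ of the shortest tour, for all $S$ at once.

Platzman and Bartholdi~\cite{PB} ordered the unit square along a space-filling curve and proved that $\tour_\prec(S)/\opt(S)=O(\log n)$ for sets of $n$ points. A logarithmic bound holds in every fixed dimension, see~\cite{JLNRS}. Bertsimas and Grigni~\cite{BG} showed that it is attained for that curve, and conjectured that a logarithmic loss is unavoidable for every order. This is true for a large class of hierarchical orders~\cite{EM}. For arbitrary orders, Hajiaghayi, Kleinberg and Leighton~\cite{HKL} proved the lower bound $\Omega((\log n/\log\log n)^{1/6})$ on the $n\times n$ grid. Kravaris~\cite{Kr} showed that every order of the square loses $\Omega((\log n/\log\log n)^{1/2})$ for infinitely many $n$. In the other direction, Christodoulou and Sgouritsa~\cite{CS} found an order of the $n\times n$ grid with loss $O(\log n/\log\log n)$, which to our knowledge is the best upper bound so far. It leaves open whether the conjecture is right at the level of exponents, that is, whether the optimal loss is $(\log n)^{1-o(1)}$. We answer this question in the negative, in every dimension. In the plane we reach the exponent $2/3$.

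The method shares its vertical--horizontal dichotomy with the proof by Stepanov and Teplitskaya~\cite{ST} that self-contracted curves have finite length. They cover the directions by finitely many cones and attach to each cone its own, not necessarily orthogonal, system of coordinates. One coordinate is almost monotone along the polygonal line under study. The ``vertical'' segments are therefore summed telescopically, and the ``horizontal'' ones are handed over to other coordinates. We use moving coordinate systems to \emph{define} the order, so that almost monotonicity holds by construction. No single system is vertical for all directions. We therefore use the systems one after another on successive scales, and show that a short curve can be horizontal on only a few of them. The last step relies on the theorem of Jones~\cite{Jo} and Okikiolu~\cite{Ok} on the flatness of rectifiable curves. As in~\cite{CS}, the order is allowed to depend on $n$.

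\section{Notation and preliminaries}

The dimension $d\ge2$ is fixed, $|\cdot|$ is the Euclidean norm, and $B(x,r)$ is a closed Euclidean ball. The letters $c$, $C$ denote positive constants depending only on $d$. Our construction has an integer parameter $k$, always assumed large in terms of $d$. We put
\[
\varepsilon:=2^{-k},\qquad r_j:=2^{-j}\quad(j\in\Z),
\]
and write $a\lesssim b$ if $a\le k^{C}b$. Dyadic cubes are half-open. A set is \emph{$r$-separated} if its points are at mutual distances at least $r$. A \emph{tube} of direction $e$, length $\rho$ and radius $W$ is a right circular cylinder with these data, $e$ being a unit vector along its axis.

Our orders are lexicographic with respect to a sequence of integer-valued functions, called \emph{labels}, which separate points. Let $X$ be a finite set with at least two points, and let $q$ be the first label which is not constant on $X$. We say that $q$ \emph{splits} $X$ into two \emph{children}: the set $X^-$ on which $q$ takes its least value, and $X^+:=X\setminus X^-$. All points of $X^-$ precede all points of $X^+$. Splitting a finite set $S$ repeatedly, we obtain $\#S-1$ sets with at least two points, which we call the \emph{nodes} of $S$.

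For a node $X$, let $x_1,x_2$ be the first and last points of $X^-$, and let $x_3,x_4$ be those of $X^+$. Put $D(X):=\diam X$ and define the \emph{excess}
\[
E(X):=|x_2-x_1|+|x_3-x_2|+|x_4-x_3|-|x_4-x_1|\in[0,3D(X)].
\]
By induction on the number of points, the open polygonal line through $S$ exceeds the distance between its endpoints by exactly the sum of all excesses. Hence
\begin{equation}\label{tel}
\tour_\prec(S)\le 2\diam S+\sum_{X}E(X).
\end{equation}
We also note that for every unit vector $e$
\begin{equation}\label{exc}
E(X)\le\sum_{m=1}^3\big(|z_m|-e\cdot z_m\big),\qquad z_m:=x_{m+1}-x_m .
\end{equation}
If $z_m\neq0$, then the label which splits $X^-$, $X$ or $X^+$ (for $m=1,2,3$ respectively) is larger at $x_{m+1}$ than at $x_m$.

We shall need one external result. For a compact set $\Gamma\subset\R^d$ and a dyadic cube $Q$ of side $s(Q)$, let $\beta(Q)$ be the least $\beta\ge0$ such that $\Gamma\cap 3Q$ lies within distance $\beta s(Q)$ of a line. Here $3Q$ is the closed concentric cube of triple side.

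\begin{theorem}[Jones~\cite{Jo} for $d=2$, Okikiolu~\cite{Ok} for all $d$]\label{jones}
If $\Gamma\subset\R^d$ is a curve of length $T$, then $\sum_Q\beta(Q)^2s(Q)\le CT$, the sum being taken over all dyadic cubes.
\end{theorem}

\section{Main results}

Put
\[
\gamma_2:=\frac23,\qquad \gamma_d:=1-\frac1{5(d-1)}\quad\text{for }d\ge3 .
\]

\begin{theorem}\label{main}
For every $n\ge16$ there is a linear order $\prec$ on $[0,1]^d$ such that
\[
\tour_\prec(S)\le C(\log n)^{\gamma_d}(\log\log n)^{C}\opt(S)
\]
for every set $S\subset[0,1]^d$ of at most $n$ points, with $C$ depending only on $d$.
\end{theorem}

\begin{corollary}
Every set $E$ of $n$ points in a $d$-dimensional normed space has a linear order such that $\tour_\prec(S)\le(\log n)^{\gamma_d+o(1)}\opt(S)$ for all $S\subset E$, where $o(1)\to0$ as $n\to\infty$, uniformly in $E$ and in the norm. In particular, the $n\times n$ grid has an order with loss $(\log n)^{2/3+o(1)}$.
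\end{corollary}

\begin{proof}
By John's theorem the norm is within a factor $\sqrt d$ of a Euclidean one. After a similarity we may assume that $E\subset[0,1]^d$, and Theorem~\ref{main} applies.
\end{proof}

\begin{remark}
Theorem~\ref{main} shows that the optimal exponent is smaller than one, but it does not determine that exponent. In the plane, none of the lower bounds quoted above has exponent larger than $1/2$. We also make no claim about a single order serving all $n$ simultaneously.
\end{remark}

The following example shows both the use and the danger of a monotone coordinate.

\begin{example}
Order the square by the second coordinate, breaking ties by the first. Every collinear set is then traversed optimally. On the other hand, the points $(i\bmod2,\,i/n)$, $i=1,\dots,n$, have a tour of length at most $5$, while the prescribed tour consists mostly of nearly horizontal segments and has length at least $n-1$.
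\end{example}

We now turn to the proof of Theorem~\ref{main}, beginning with a model situation.

\section{The idea of the proof: points on a line}\label{easy}

Nothing in this section is used later. Let $d=2$, and let $(u_j,v_j)$ be the standard basis rotated by the angle $jk\varepsilon$. Order the plane by the labels
\[
\Big\lfloor\frac{u_j\cdot x}{\varepsilon r_j}\Big\rfloor,\qquad \Big\lfloor\frac{v_j\cdot x}{r_j}\Big\rfloor,\qquad j=0,1,2,\dots,
\]
called the \emph{height} label and the \emph{lateral} label of \emph{level} $j$. A node has the level and the type of the label which splits it. Let $S$ consist of $n$ points on a segment of length $1$ and direction $e$, and put $\psi_j:=|u_j\cdot e|$. We show that $\tour_\prec(S)\lesssim\varepsilon^{-1}+\varepsilon\log n$.

{\em Step 1}. There are $\lesssim\varepsilon^{-1}$ nodes of level $0$. For $j\ge1$, the points with given labels of levels less than $j$ form a convex set contained in a rectangle of size $\varepsilon r_{j-1}\times r_{j-1}$. The labels of level $j$ take $\lesssim1$ values on it. So the nodes of level $j$ have total diameter $\lesssim1$, and each has diameter $\lesssim\min(r_j,\varepsilon r_j/\psi_j)$. Their number is $\lesssim1/(\varepsilon r_j)$, since this bounds the number of changes along the segment of the labels of levels at most $j$. The levels with $r_j<1/n$ contribute $\lesssim1$ in all.

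{\em Step 2}. The lateral label of level $j$ changes $\lesssim1/r_j$ times along the segment. Hence the lateral nodes of this level have total diameter $\lesssim\min(1,\varepsilon/\psi_j)$.

Consider the height nodes of level $j$. If $\psi_j\le2k^2\varepsilon$, the segment is horizontal at this level, and we bound their total excess by Step~1. Otherwise it is vertical: the heights of levels $j,\dots,j+2k$ all increase along it in the same direction, say $e$. A term in~\eqref{exc} then vanishes unless it comes from a lateral child or from a child of level greater than $j+2k$. Lateral nodes have already been counted. The other terms are $\lesssim\varepsilon^2r_j$ each, hence $\lesssim\varepsilon$ in all.

{\em Step 3}. Thus level $j$ costs $\lesssim\min(1,\varepsilon/\psi_j)$. Since $u_j$ rotates uniformly, the sum of these numbers over $j\le\log_2n$ is $\lesssim1+\varepsilon\log n$, and~\eqref{tel} gives the claim.

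\subsection*{What has to be added in general}
\begin{itemize}
\item[(i)] Walls of many different levels may pass through one small ball and cut it into many slivers. We prevent this by rounding points to a dyadic grid before computing the labels.
\item[(ii)] The shortest tour of a general set is not straight. Where it is far from a line we use a crude bound, and Theorem~\ref{jones} shows that such places are rare.
\item[(iii)] The direction of the shortest tour changes from scale to scale, and it might follow the rotating horizontal direction. Our axes turn faster than a flat curve can, so that following them requires non-flat scales.
\end{itemize}

\section{Preliminary constructions}

\subsection{Moving coordinate systems}
Put
\[
\sigma:=\varepsilon^{1/(d-1)},\qquad \eta:=\varepsilon\ \text{ if }d=2,\qquad \eta:=\varepsilon^2\ \text{ if }d\ge3 .
\]
Given bases $(u_j^1,\dots,u_j^d)$, $j\in\Z$, and a unit vector $e$, we write
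\[
\delta_j(e):=\min_a|u_j^a\cdot e|,\qquad g_j(e):=\frac{\varepsilon}{\max(\varepsilon,\delta_j(e))}.
\]
So $g_j(e)$ is small when $e$ is far from all coordinate hyperplanes of the $j$-th system. The next lemma is proved in the Appendix.

\begin{lemma}\label{frames}
There are a constant $C_0=C_0(d)$ and, for every large $k$, bases $(u_j^1,\dots,u_j^d)$, $j\in\Z$, of unit vectors with the following properties.
\begin{itemize}
\item[(a)] $|x|\le C_0\max_a|u_j^a\cdot x|$ for all $x$ and $j$.
\item[(b)] $|u_{j+1}^a-u_j^a|\le k\varepsilon$ for all $a$ and $j$.
\item[(c)] Let $K$ be a constant depending only on $d$, and let $k$ be large in terms of $K$. If $i$ runs over $m$ consecutive integers and the unit vectors $e_i$ satisfy $|e_{i+1}-e_i|\le K\eta$, then $\sum_ig_i(e_i)\lesssim\sigma(m+\varepsilon^{-1})$.
\end{itemize}
\end{lemma}

We fix these bases and abbreviate $u_j:=u_j^1$. As $\eta\le\varepsilon$ and the $u_j^a$ are unit vectors,
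\begin{equation}\label{gstable}
g_j(e)\le C'g_j(e')\quad\text{whenever }|e\pm e'|\le C\varepsilon\text{ for one of the two signs},
\end{equation}
and this applies in particular to errors of size $C\eta$.

\subsection{The order}
Let $h_j:=\varepsilon^{\lceil j/k\rceil+3}$, so that
\begin{equation}\label{mesh}
\varepsilon^4r_j<h_j\le\varepsilon^3r_j .
\end{equation}
Let $\pi_j(x)$ be the lower corner of the dyadic cube of side $h_j$ containing $x$. Then $|\pi_j(x)-x|\le\sqrt d\,h_j$, and the map $\pi_j$ changes only once every $k$ levels. For $j\ge-k$, the labels of \emph{level} $j$ are
\[
q_j^1(x):=\Big\lfloor\frac{u_j\cdot\pi_j(x)}{\varepsilon r_j}\Big\rfloor,\qquad
q_j^a(x):=\Big\lfloor\frac{u_j^a\cdot\pi_j(x)}{r_j}\Big\rfloor\quad(a=2,\dots,d).
\]
The first is the \emph{height} label, and the others are \emph{lateral}. We order $[0,1]^d$ lexicographically by $q_{-k}^1,\dots,q_{-k}^d,q_{-k+1}^1,\dots$. A node has the level and the type of the label which splits it. A \emph{cell} of level $j$ is a class of points having the same labels at all levels up to $j$.

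Fix a power of two $A\ge\max(8,4C_0+1,\sqrt d+1)$. If $x,y\in[0,1]^d$ have the same labels at all levels less than $j$, then
\begin{equation}\label{size}
|x-y|\le(A-1)r_j,\qquad |u_j\cdot(x-y)|\lesssim\varepsilon r_j .
\end{equation}
For $j=-k$ this holds because $\varepsilon r_{-k}=1$. For $j>-k$ we have $|u_{j-1}\cdot(x-y)|\le2\varepsilon r_{j-1}$ and $|u^a_{j-1}\cdot(x-y)|\le2r_{j-1}$ for all $a$, and we apply (a) and (b). In particular, the labels separate points, and~\eqref{size} holds for any two points of a node of level $j$.

\begin{lemma}\label{count}
Let $Z\subset[0,1]^d$ have diameter $\lesssim r_j$, and let $H$ be the oscillation of $u_j\cdot x$ on $Z$. Then $Z$ meets $\lesssim1+H/(\varepsilon r_j)$ cells of level $j$.
\end{lemma}

\begin{proof}
Divide $Z$ into $\lesssim1+H/(\varepsilon r_j)$ pieces, each contained in a dyadic cube of side $r_j$, on each of which $u_j\cdot x$ oscillates by at most $\varepsilon r_j$. It suffices to show that such a piece $P$ meets $\lesssim1$ cells.

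For $i\le j-4k$ we have $h_i\ge r_j$ by~\eqref{mesh}, so the labels of level $i$ are constant on $P$. For $j-4k<i\le j$, property (b) shows that $u_i\cdot\pi_i(x)$ oscillates on $P$ by at most
\[
\varepsilon r_j+4k^2\varepsilon\sqrt d\,r_j+2\sqrt d\,h_i\lesssim\varepsilon r_i .
\]
The functions $u^a_i\cdot\pi_i(x)$ oscillate by at most $Cr_i$. So each label of these levels takes $\lesssim1$ values on $P$. These levels involve at most five different maps $\pi_i$. The labels computed with one such map $\pi$ are determined by the position of $\pi(x)$ relative to $M\lesssim1$ hyperplanes, for which there are at most $CM^d$ possibilities. Multiplying the five bounds, we get the claim.
\end{proof}

Each node of level $j$ is a union of at least two sets of the form $S\cap(\text{cell of level }j)$, and two nodes are either disjoint or nested. Therefore \emph{the number of nodes of level $j$ contained in a set is at most the number of cells of level $j$ which meet this set}.

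\begin{lemma}\label{tube}
Let $Z$ be a tube of direction $e$, length $\rho$ and radius $W$, where $W\le\rho\lesssim r_j$. Then the nodes $X\subset Z$ of level $j$ satisfy
\[
|u_j\cdot e|\,D(X)\lesssim\varepsilon r_j+W,\qquad \sum_XD(X)\lesssim\rho\Big(1+\frac W{\varepsilon r_j}\Big).
\]
\end{lemma}

\begin{proof}
Put $\psi:=|u_j\cdot e|$. For $x,y\in X$, the component of $x-y$ orthogonal to $e$ has length at most $2W$. So~\eqref{size} gives $\psi|e\cdot(x-y)|\lesssim\varepsilon r_j+W$, and the first estimate follows. By Lemma~\ref{count}, the number of nodes in question is
\[
\lesssim\Big(1+\frac W{\varepsilon r_j}\Big)+\frac{\psi\rho}{\varepsilon r_j}.
\]
To get the second estimate, multiply the first term by the bound $D(X)\le3\rho$. If $\psi\ne0$, multiply the second term by the bound $D(X)\lesssim(\varepsilon r_j+W)/\psi$.
\end{proof}

\subsection{Flat scales of the shortest tour}
From now on we fix $n\ge16$ and a set $S\subset[0,1]^d$ with $2\le\#S\le n$. Let $\Gamma$ be a shortest closed polygonal line through $S$, and put
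\[
T:=\opt(S),\qquad\Delta:=\diam S=\diam\Gamma\le T,\qquad
\Lambda:=\sigma\big(\log n+\varepsilon^{-1}\eta^{-2}\big).
\]
The numbers $\varepsilon\log n$, $\varepsilon^{-1}$ and $\eta^{-2}$ are all at most $\Lambda$. The relevant scales are
\[
I:=\{i\in\Z\colon \Delta/(An)\le r_i\le\Delta/2\},\qquad \#I\le C\log n .
\]
For $i\in I$ let $N_i$ be a maximal $r_i$-separated subset of $\Gamma$.

For $x\in\Gamma$ and $i\in I$, let $\beta_i(x)\in[0,1]$ be the least $\beta$ such that $\Gamma\cap B(x,Ar_i)$ lies within distance $\beta Ar_i$ of a line. Let $e_i(x)$ be a unit vector along such a line. We call the pair $(x,i)$ \emph{flat} if $\beta_i(x)\le\eta$, and define its \emph{weight} by
\[
w_i(x):=\begin{cases}g_i(e_i(x))&\text{if }(x,i)\text{ is flat},\\ \beta_i(x)^2/\eta^2&\text{otherwise}.\end{cases}
\]
Apply Lemma~\ref{tube} with $\rho=2Ar_i$ and $W=\beta_i(x)Ar_i$. If $r_i\lesssim r_j$, it shows that the nodes of level $j$ contained in $B(x,Ar_i)$ satisfy
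\begin{equation}\label{ball}
\sum_XD(X)\lesssim r_i\Big(1+\frac{\beta_i(x)}\varepsilon\Big)\lesssim
\begin{cases}r_i&\text{if }(x,i)\text{ is flat},\\ r_iw_i(x)&\text{otherwise}.\end{cases}
\end{equation}

The following lemma expresses the fact that $\Gamma$ is rarely horizontal.

\begin{lemma}\label{weights}
$\displaystyle\sum_{i\in I}\sum_{x\in N_i}r_iw_i(x)\lesssim\Lambda T$.
\end{lemma}

\begin{proof}
{\sc Step 1}. If $Q$ is the dyadic cube of side $Ar_i$ containing $x$, then $\beta_i(x)\le\beta(Q)$. This cube contains at most $C$ points of any $r_i$-separated set. By Theorem~\ref{jones}, the non-flat pairs therefore contribute at most $C\eta^{-2}T$.

{\sc Step 2}. Since $r_i\le\Delta/2$, for every $x\in\Gamma$ there is an arc $\Gamma_{x,i}\subset\Gamma\cap B(x,r_i)$ joining $x$ to a point at distance $r_i$ from it. If $(y,i')$ is flat, then every chord of $\Gamma\cap B(y,Ar_{i'})$ of length at least $r_{i'}/2$ has direction within $C\eta$ of $\pm e_{i'}(y)$. Comparing two directions with the chord of one and the same arc, we find a constant $K=K(d)$ such that, for a suitable sign,
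\begin{align}
|e_i(x)\pm e_i(y)|&\le K\eta&&\text{if $(x,i)$, $(y,i)$ are flat and }|x-y|\le2r_i,\label{near}\\
|e_{i+1}(y)\pm e_i(y)|&\le K\eta&&\text{if $(y,i)$, $(y,i+1)$ are flat}.\label{next}
\end{align}

Consider the hyperplanes $\Pi=\{z\colon z_a=\tau\}$ orthogonal to the standard axes, with Lebesgue measure $d\tau$ on each of the $d$ families. The variation of each coordinate along $\Gamma$ is at most $T$, so
\begin{equation}\label{crofton}
\int\#(\Gamma\cap\Pi)\,d\Pi\le dT .
\end{equation}
Let $F(\Pi)$ be the sum of $w_i(x)$ over the flat pairs $(x,i)$ with $i\in I$, $x\in N_i$ and $\Gamma_{x,i}\cap\Pi\ne\emptyset$. The hyperplanes meeting $\Gamma_{x,i}$ have measure at least $r_i$. Hence it remains to prove that $\int F\,d\Pi\lesssim\Lambda T$.

{\sc Step 3}. Fix $\Pi$ with $\Gamma\cap\Pi$ finite. Choose maximal $r_i$-separated subsets $Y_i\subset\Gamma\cap\Pi$, $i\in I$, which increase with $i$. For each pair $(x,i)$ counted in $F(\Pi)$ there is a point $y\in Y_i$ with $|x-y|\le2r_i$, and each pair $(y,i)$ serves at most $C$ points $x$. We have $w_i(x)\le C\min(1,w_i(y))$. This is trivial if $(y,i)$ is not flat, and follows from~\eqref{near} and~\eqref{gstable} otherwise. Thus
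\[
F(\Pi)\le C\sum_{y\in\Gamma\cap\Pi}\ \sum_{i\colon y\in Y_i}\min(1,w_i(y)).
\]
For a fixed $y$, the inner sum runs over an interval of integers. Let $b(y)$ be the number of non-flat pairs $(y,i)$ in it. The other indices form at most $b(y)+1$ runs of consecutive integers. By~\eqref{next}, Lemma~\ref{frames}(c) applies to each run after a choice of signs. As $\sigma\varepsilon^{-1}\ge1$, the inner sum is
\[
\lesssim\sigma\,\#I+\sigma\varepsilon^{-1}(b(y)+1).
\]
As in Step~1,
\[
\sum_yb(y)\le\eta^{-2}\sum_{i\in I}\sum_{y\in Y_i}\beta_i(y)^2\le C\eta^{-2}\sum_{Q\colon Q\cap\Pi\ne\emptyset}\beta(Q)^2 .
\]
Consequently,
\[
F(\Pi)\lesssim\sigma(\log n+\varepsilon^{-1})\,\#(\Gamma\cap\Pi)+\sigma\varepsilon^{-1}\eta^{-2}\sum_{Q\colon Q\cap\Pi\ne\emptyset}\beta(Q)^2 .
\]
The hyperplanes meeting $Q$ have measure $d\,s(Q)$. Integrating and using~\eqref{crofton} and Theorem~\ref{jones}, we obtain $\int F\,d\Pi\lesssim\Lambda T$.
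\end{proof}

\section{Estimate of the tour}

Theorem~\ref{main} is a consequence of the following estimate.

\begin{proposition}\label{key}
For the order constructed above, $\tour_\prec(S)\lesssim\Lambda\opt(S)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
If $d=2$, then $\Lambda=\varepsilon\log n+\varepsilon^{-2}$, and we take $\varepsilon$ comparable to $(\log n)^{-1/3}$. If $d\ge3$, then $\Lambda=\varepsilon^{1/(d-1)}(\log n+\varepsilon^{-5})$, and we take $\varepsilon$ comparable to $(\log n)^{-1/5}$. In both cases this can be done with $k$ as large as required in terms of $d$ and with $k\le C\log\log n$. Then $\Lambda\le C(\log n)^{\gamma_d}$, and Proposition~\ref{key} gives the result.
\end{proof}

To prove the proposition we divide the nodes into three groups. A node $X$ of level $j$ is called \emph{minor} if
\[
D(X)\le\Delta/n,\quad\text{or}\quad r_j>\Delta/2,\quad\text{or}\quad D(X)\le\varepsilon^2r_j .
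\]
If the first two conditions fail, then $j\in I$ by~\eqref{size}. The other two groups consist of the lateral nodes and the height nodes which are not minor.

\subsection{Minor nodes}

\begin{lemma}\label{minor}
The sum of the diameters of the minor nodes is $\lesssim\Lambda T$.
\end{lemma}

\begin{proof}
The nodes with $D(X)\le\Delta/n$ contribute at most $\Delta$.

For the levels with $r_j\ge\varepsilon^{-4}\Delta$ we have $h_j>\Delta$. All their labels are thus constant on the dyadic cubes of one fixed side greater than $\Delta$. Since $S$ meets at most $2^d$ such cubes, these levels have fewer than $2^d$ nodes in all. There are at most $4k+2$ further levels with $r_j>\Delta/2$. Each contributes $\lesssim\Delta/\varepsilon$, by Lemma~\ref{tube} with $\rho=2\Delta$ and $W=\Delta$.

Finally, let $j\in I$. Divide $\Gamma$ into at most $2T/(\varepsilon r_j)$ arcs of length at most $\varepsilon r_j$. Applying Lemma~\ref{count} to each arc, we see that there are $\lesssim T/(\varepsilon r_j)$ nodes of level $j$. Those with $D(X)\le\varepsilon^2r_j$ contribute $\lesssim\varepsilon T$, and summation over $j\in I$ gives $\lesssim\varepsilon T\log n$.
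\end{proof}

\subsection{Lateral nodes}

\begin{lemma}\label{lateral}
The sum of the diameters of all lateral nodes is $\lesssim\Lambda T$.
\end{lemma}

\begin{proof}
By Lemma~\ref{minor} we need only consider levels $j\in I$. By~\eqref{size}, every node of level $j$ lies in a ball $B(x,Ar_j)$ with $x\in N_j$. In view of Lemma~\ref{weights}, it suffices to show that the lateral nodes of level $j$ in this ball have total diameter $\lesssim r_jw_j(x)$.

Put $e:=e_j(x)$ and $\delta:=\delta_j(e)$. If $(x,j)$ is not flat, or if $\delta\le\varepsilon$, the claim is contained in~\eqref{ball}. So let $(x,j)$ be flat and $\delta>\varepsilon$, which means that $w_j(x)=\varepsilon/\delta$. The nodes in question lie in a tube $Z$ of direction $e$, length $2Ar_j$ and radius $A\varepsilon r_j$. By Lemma~\ref{tube}, each of them has diameter $\lesssim\varepsilon r_j/\delta$.

Such a node $X$ contains points $y,y'$ with $q_j^a(y)<m\le q_j^a(y')$, for some $a\ge2$ and some integer $m$. There are at most $C$ possible pairs $(a,m)$, and we fix one. Changing the sign of $e$ if necessary, we have $\lambda:=u_j^a\cdot e\ge\delta$. There is a number $t$, independent of $X$, such that
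\[
\big|u_j^a\cdot\pi_j(z)-mr_j-\lambda(e\cdot z-t)\big|\le C\varepsilon r_j\quad\text{for all }z\in Z .
\]
Hence $e\cdot y\le t+C\varepsilon r_j/\delta$ and $e\cdot y'\ge t-C\varepsilon r_j/\delta$. Together with the bound on $D(X)$, this gives $|e\cdot z-t|\lesssim\varepsilon r_j/\delta$ for all $z\in X$. All nodes with the given pair $(a,m)$ therefore lie in one tube of length $\lesssim\varepsilon r_j/\delta$ and radius $A\varepsilon r_j$. By Lemma~\ref{tube}, their total diameter is $\lesssim\varepsilon r_j/\delta$.
\end{proof}

\subsection{Height nodes}
The total diameter of these nodes may be as large as $T\log n$, so here we must use monotonicity. Let $D'(X)$ denote the sum of the diameters of those children of $X$ which are lateral nodes.

\begin{lemma}\label{height}
The sum of the excesses of the height nodes which are not minor is $\lesssim\Lambda T$.
\end{lemma}

\begin{proof}
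Let $X$ be such a node, of level $j$ and diameter $D$. We examine it on its own scale. Choose $i$ with $2r_i<D\le4r_i$. Then $i\in I$, and $X\subset B(x,Ar_i)$ for some $x\in N_i$. We assign $X$ to the pair $(x,i)$. Since $\varepsilon^2r_j<D\le Ar_j$, we have $r_i\le Ar_j$ and
\begin{equation}\label{window}
|j'-i|\le4k\quad\text{for }j\le j'\le j+3k .
\end{equation}
In particular, the nodes assigned to $(x,i)$ belong to $\lesssim1$ levels. By~\eqref{ball}, their total diameter is $\lesssim r_i$ if $(x,i)$ is flat, and $\lesssim r_iw_i(x)$ otherwise. In the latter case we simply use $E(X)\le3D$. In the flat case we claim that
\begin{equation}\label{local}
E(X)\lesssim w_i(x)D+D'(X).
\end{equation}
Granting this, the sum to be estimated is
\[
\lesssim\sum_{i\in I}\sum_{x\in N_i}r_iw_i(x)+\sum_XD'(X).
\]
Every node is a child of at most one node, so Lemmata~\ref{weights} and~\ref{lateral} finish the proof.

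It remains to prove~\eqref{local}. Put $e:=e_i(x)$ and $\delta:=\delta_i(e)$. If $\delta\le8k^2\varepsilon$, then $1\lesssim w_i(x)$ and the claim is trivial. Otherwise $w_i(x)=\varepsilon/\delta$. Choose the sign of $e$ so that $u_i\cdot e\ge\delta$. By~\eqref{window} and Lemma~\ref{frames}(b),
\begin{equation}\label{vertical}
u_{j'}\cdot e\ge\delta/2\quad\text{for }j\le j'\le j+3k .
\end{equation}
Let $z$ be a nonzero vector among $z_1,z_2,z_3$ in~\eqref{exc}. Let $Y\in\{X^-,X,X^+\}$ be the corresponding node, and let $j'\ge j$ be its level. There are three cases.
\begin{itemize}
\item[(i)] $Y$ is lateral. Then it is a child of $X$, and $|z|-e\cdot z\le2D'(X)$.
\item[(ii)] $j'>j+3k$. Then $|z|\le Ar_{j'}\le A\varepsilon^3r_j\le A\varepsilon D$ by~\eqref{size}.
\item[(iii)] $Y$ is a height node and $j'\le j+3k$. The label $q^1_{j'}$ increases from the initial point of $z$ to its endpoint. By~\eqref{mesh},
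\[
u_{j'}\cdot z\ge-2\sqrt d\,h_{j'}\ge-C\varepsilon D .
\]
By flatness, the component $z^\perp$ of $z$ orthogonal to $e$ satisfies $|z^\perp|\le C\varepsilon D$. Hence $(u_{j'}\cdot e)(e\cdot z)\ge-C\varepsilon D$, and~\eqref{vertical} gives $e\cdot z\ge-C\varepsilon D/\delta$. Therefore
\[
|z|-e\cdot z\le|z^\perp|+|e\cdot z|-e\cdot z\le C\varepsilon D/\delta .
\]
\end{itemize}
Since $\delta\le1$, inserting these bounds in~\eqref{exc} gives~\eqref{local}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Use~\eqref{tel}. For the minor nodes and the lateral nodes, combine the bound $E(X)\le3D(X)$ with Lemmata~\ref{minor} and~\ref{lateral}. The remaining nodes are covered by Lemma~\ref{height}.
\end{proof}

\appendix
\section{Construction of the coordinate systems}

\begin{proof}[Proof of Lemma~\ref{frames} for $d=2$]
Put $\omega:=k\varepsilon$, and let $(u_j^1,u_j^2)$ be the standard basis rotated by the angle $j\omega$. Properties (a) and (b) are clear. In (c), write $e_i=(\cos\theta_i,\sin\theta_i)$ with
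\[
|\theta_{i+1}-\theta_i|\le2K\varepsilon\le\omega/2 .
\]
The numbers $\varphi_i:=i\omega-\theta_i$ increase at each step by an amount between $\varepsilon$ and $2\omega$, and
\[
\delta_i(e_i)\ge\tfrac12\dist\big(\varphi_i,\tfrac\pi2\Z\big).
\]
Group the indices according to the point of $\frac\pi2\Z$ nearest to $\varphi_i$. There are at most $2m\omega+2$ groups. As the $\varphi_i$ are $\varepsilon$-separated, each group contributes at most $C(1+\sum_{1\le p\le1/\varepsilon}1/p)\le Ck$ to $\sum_ig_i(e_i)$. The whole sum is thus $\lesssim\varepsilon m+1=\sigma(m+\varepsilon^{-1})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{frames} for $d\ge3$]
Let $\mu(t):=(1,t,\dots,t^{d-1})$ and $t_j:=\dist(j\varepsilon,2\Z)\in[0,1]$, and put
\[
u_j^a:=\frac{\mu(t_j+a)}{|\mu(t_j+a)|},\qquad a=1,\dots,d .
\]
The Vandermonde determinant of the vectors $\mu(t+1),\dots,\mu(t+d)$ is a nonzero constant, which gives (a). Property (b) holds for large $k$ because $|t_{j+1}-t_j|\le\varepsilon$.

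For (c), divide the indices into at most $\varepsilon m+1$ blocks of at most $\varepsilon^{-1}$ consecutive integers. Since $\eta=\varepsilon^2$, all the vectors $e_i$ in one block are within $K\varepsilon$ of a fixed unit vector $e$. By~\eqref{gstable}, it suffices to show that the sum of $g_i(e)$ over a block is at most $C\sigma/\varepsilon$.

For each $a$, the polynomial $P(t):=\mu(t+a)\cdot e$ has degree at most $d-1$. By compactness, $|P(t^*)|\ge c$ for some $t^*\in[0,1]$. For every complex root $\zeta$ of $P$ and every $t\in[0,1]$,
\[
\frac{|t-\zeta|}{|t^*-\zeta|}\ge\frac{|t-\zeta|}{|t-\zeta|+1}\ge\frac12\min(1,|t-\zeta|).
\]
Hence $|P(t)|\ge c\,s(t)^{d-1}$, where $s(t)$ is the minimum of $1$ and the distances from $t$ to the roots. Within a block, $t_i$ takes each value in $\varepsilon\Z\cap[0,1]$ at most twice. So the sum of $\min(1,C\varepsilon/|P(t_i)|)$ over the block is at most
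\[
C+C\sum_{p\ge0}\min\Big(1,\frac{\varepsilon}{(p\varepsilon)^{d-1}}\Big)\le C\frac\sigma\varepsilon .
\]
In the last step we split the series at $p=\sigma/\varepsilon$ and used $\sigma^{d-1}=\varepsilon$ and $d-1\ge2$. Summing over $a$ completes the proof.
\end{proof}

\end{document}
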